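\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\arcosh}{\operatorname{arcosh}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\d}{{\mathrm d}}

\begin{document}

\title{An irrational $2$-adic $L$-value of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Several individual values of the Kubota--Leopoldt $L$-functions are known to be irrational, among them the $2$-adic Catalan constant. We prove an analogue for an elliptic curve with complex multiplication by $\Q(\sqrt{-7})$: its $2$-adic $L$-value at the non-critical point $s=0$, which is an element of $\Q(\sqrt{-7})\otimes\Q_2$, has both coordinates irrational. The same argument gives the irrationality of two real ${}_3F_2$-values and, for every prime $\ell$, of an infinite family of $\ell$-adic ones. The arithmetic input is a cancellation of denominators at the supersingular primes.
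\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Critical values of $L$-functions, once divided by suitable periods, are algebraic numbers, and they satisfy congruences which allow one to pass to $p$-adic limits. The limits at non-critical points are expected to be transcendental unless they vanish for a trivial reason, but even irrationality is known for few of them. For Dirichlet $L$-functions, Calegari \cite{Ca05} proved that $\zeta_2(3)$, $\zeta_3(3)$ and the $2$-adic Catalan constant are irrational. Beukers \cite{Be08} added values of the $p$-adic Hurwitz zeta function, and Calegari, Dimitrov and Tang \cite{CDT25} treated $\zeta_2(5)$; see also \cite{KP24,LS23,LSZ25}.

The next case is that of an elliptic curve with complex multiplication. Here the critical values were shown to be algebraic by Damerell \cite{Da70} and were interpolated by Vishik and Manin \cite{VM74} and by Katz \cite{Ka76}. The first non-critical value, at $s=0$, is the $p$-adic counterpart of the complex value at $s=2$; Coleman and de Shalit \cite{CdS88} relate such values to regulators on $K_2$. To our knowledge, the literature contains no irrationality statement for a specified value of this kind. The purpose of this note is to prove one.

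Let $K=\Q(\sqrt{-7})$ and $\omega=(1+\sqrt{-7})/2$, so that $2$ splits in $K$ into $\fp=(\omega)$ and $\bar\fp$. For $\alpha\in\Z[\omega]$ coprime to $2$, put
$$
\kappa(\alpha)=\chi_{-8}(\alpha\bmod\fp^3)\,\chi_8(\alpha\bmod\bar\fp^3),
$$
where $\chi_D$ is the quadratic character of discriminant $D$ and both residue rings are identified with $\Z/8\Z$. As $\kappa(-1)=-1$, the rule $\psi((\alpha))=\kappa(\alpha)\alpha$ defines a Hecke character of $K$. It is the character of an elliptic curve over $K$, a quadratic twist of $X_0(49)$. For odd $k\ge3$ consider the critical values and their normalisations
$$
L(\bar\psi^k,k)=\frac12\sum_{\alpha}\frac{\kappa(\alpha)}{\alpha^k},
\qquad
\Lambda_k=\frac{(k-1)!\,L(\bar\psi^k,k)}{2\sqrt2\,\Omega^k},
\quad\text{where}\;\Omega=\pi\,\frac{\eta(2\omega)^4}{\eta(\omega)^2}
$$
and $\eta$ is Dedekind's function. For example,
$$
\Lambda_3=-8-3\sqrt{-7}\quad\text{and}\quad\Lambda_7=124200+46845\sqrt{-7}.
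$$
The formal substitution $k=-1$ turns $L(\bar\psi^k,k)$ into $L(\psi,0)$. Accordingly, by the $2$-adic $L$-value of the curve at $s=0$ we mean the limit in the following statement.

\begin{theorem}
\label{th1}
We have $\Lambda_k\in\Z[\sqrt{-7}]$ for positive $k\equiv3\pmod4$. As $k$ tends to $-1$ in $\Z_2$, these numbers converge in $K\otimes\Q_2$ to a limit $X+Y\sqrt{-7}$, and both $X\in\Q_2$ and $Y\in\Q_2$ are irrational. In particular, the limit does not belong to~$K$.
\end{theorem}

The two coordinates turn out to be values of the series
$$
F(a,b;z)={}_3F_2\biggl(\begin{matrix}1,\,1,\,1\\a+1,\,b+1\end{matrix}\biggm|z\biggr)
=\sum_{n=0}^\infty\frac{n!^2}{(a+1)_n(b+1)_n}\,z^n,
$$
where $(a)_n=a(a+1)\dotsb(a+n-1)$. For this series we prove the following.

\begin{theorem}
\label{th2}
For $a\in\{\frac14,\frac34\}$, the $2$-adic number $F(a,a;64)$ and the real number $F(a,a;\frac1{64})$ are irrational.
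\end{theorem}

\begin{theorem}
\label{th3}
Let $\ell$ be a prime, and let $a,b\in\Z[1/\ell]$ be such that none of $a$, $b$, $a+b$ is an integer. Then the $\ell$-adic number $F(a,b;1)$ is irrational.
\end{theorem}

General criteria for the irrationality of hypergeometric values come from Pad\'e approximations (see \cite{DHK25} and the references there), and they require the series to converge sufficiently fast. Theorem~\ref{th3} has no condition of this type.

Our proof follows the scheme of Calegari, Dimitrov and Tang \cite{CDT24}. A rational value would produce several linearly independent power series with moderate denominators and a large domain of holomorphy, and an arithmetic holonomy bound excludes this. The use of the involution $x\mapsto x/(x-1)$ and of a two-to-one map from the disc is also taken from \cite{CDT24}, while the double integral in the bound goes back to Bost and Charles \cite{BC22}.

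For general parameters, the denominators one expects for our series grow like $e^{2n}$, which is too much for the argument. Complex multiplication lowers the growth to $e^{3n/2}$. A cancellation of denominators caused by a pole at a CM point is known for meromorphic modular forms: it occurs at all primes for the magnetic forms of \cite{LN19,PZ22}, and congruences at supersingular primes are studied in \cite{ALS25,BGKMR26,Zh25}. Lemmas~\ref{lem-den} and~\ref{lem-ss} below give a hypergeometric version of this phenomenon, with a direct proof.

\section{Eisenstein series at a CM point}
\label{eis}

In this section we deduce Theorem~\ref{th1} from Theorem~\ref{th2}. No general theory of $p$-adic $L$-functions is needed for this.

Write $q=e^{2\pi i\tau}$ and $\delta=q\,\d/\d q$, and put
$$
\Theta=\frac{\eta(\tau)^4}{\eta(2\tau)^2}=\biggl(\sum_{n\in\Z}(-1)^nq^{n^2}\biggr)^2,
\qquad
\Psi=\frac{\eta(2\tau)^4}{\eta(\tau)^2}=q^{1/4}(1+2q+\dotsb),
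$$
$$
u^{1/4}=\frac\Psi\Theta,\qquad M=\frac{\delta u}u=1+24q+\dotsb,\qquad w=\frac M{\Theta^2}.
$$
We recall some classical facts. The function $u=q\prod_{n\ge1}(1+q^n)^{24}$ is a Hauptmodul for $\Gamma_0(2)$, and $j=(1+256u)^3/u$. The modular forms for $\Gamma_0(2)$ are the polynomials in $M$ and $\Psi^4$, and $w^2=1+64u$. The transformation law of $\eta$ gives
\begin{equation}
\Theta\Bigl(\frac{-1}{2\tau}\Bigr)=-4i\tau\Psi(\tau),\quad
\Psi\Bigl(\frac{-1}{2\tau}\Bigr)=-\frac{i\tau}2\Theta(\tau),\quad
M\Bigl(\frac{-1}{2\tau}\Bigr)=-2\tau^2M(\tau).
\label{fricke}
\end{equation}
Finally, Jacobi's inversion formula followed by a quadratic transformation reads $\Theta={}_2F_1(\frac14,\frac14;1;-64u)$, and $\tau\Theta$ is a second solution of the corresponding hypergeometric equation.

With $\chi=\chi_{-4}$, an odd integer $k$ and $r\in\{1,3\}$, define
$$
G_{k,r}=\sum_{\substack{n>0\\n\equiv r\bmod4}}q^{n/4}\sum_{d\mid n}\chi(d)d^{k-1}.
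$$
For $k\ge3$ and odd $m>0$, the Lipschitz formula says that
$$
\sum_{n\in\Z}\frac{i^{-rmn}}{(m\tau+n)^k}=C_k\sum_{\substack{d>0\\d\equiv rm\bmod4}}d^{k-1}q^{dm/4},
\quad\text{where}\;C_k=\frac{4(-\pi i/2)^k}{(k-1)!}.
$$
Summing over $m$ we obtain
\begin{equation}
\frac12\sum_{\substack{m,n\in\Z\\m\;\text{odd}}}\frac{\chi(m)\,i^{-rmn}}{(m\tau+n)^k}=\chi(r)\,C_k\,G_{k,r}(\tau).
\label{lattice}
\end{equation}

For $k\equiv3\pmod4$, including $k=-1$, define power series $A_k(u)$ and $B_k(u)$ by
\begin{equation}
G_{k,1}=\Theta^ku^{1/4}w\,A_k(u)\quad\text{and}\quad G_{k,3}=\Theta^ku^{3/4}B_k(u).
\label{AB}
\end{equation}

\begin{lemma}
\label{lem-AB}
For positive $k\equiv3\pmod4$ we have $A_k,B_k\in\Z[u]$. If also $k\equiv-1\pmod{2^s}$, then $A_k\equiv A_{-1}$ and $B_k\equiv B_{-1}$ modulo $2^s\Z_2[[u]]$. Moreover,
$$
A_{-1}(u)=F(\tfrac14,\tfrac14;-64u)\quad\text{and}\quad B_{-1}(u)=\tfrac89\,F(\tfrac34,\tfrac34;-64u).
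$$
\end{lemma}

\begin{proof}
The numerator in \eqref{lattice} does not change when $m$ is replaced by $m+2n$. Hence $G_{k,r}$ is invariant in weight $k$ under $\tau\mapsto\tau/(2\tau+1)$. The same holds for $\Psi$ in weight~$1$, by \eqref{fricke} and the periodicity of $\Theta$. Under $\tau\mapsto\tau+1$, both $G_{k,r}$ and $\Psi^r$ are multiplied by $i^r$. The function $\Psi$ vanishes neither in the upper half-plane nor at the cusp $0$, and $G_{k,r}=O(q^{r/4})$. Therefore $G_{k,r}/\Psi^r$ is a holomorphic modular form of weight $k-r$ for $\Gamma_0(2)$. Writing it as a polynomial in $M=\Theta^2w$ and $\Psi^4=\Theta^4u$, we see that $A_k$ and $B_k$ are polynomials. Their coefficients are integers, because $\Theta$, $w$ and $(u/q)^{1/4}$ are units of the ring $\Z[[q]]=\Z[[u]]$.

If $2^s$ divides $k+1$, then $d^{k+1}\equiv1\pmod{2^s}$ for odd $d$, and $\Theta^{k+1}\equiv1\pmod{2^s}$ because $\Theta\equiv1\pmod2$. This gives the congruences.

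Now let $\vartheta=u\,\d/\d u$ and $\mathcal L_a=\vartheta^2+64u(\vartheta+a)^2$. For any function $y$ we have
$$
\delta^2(y/\Theta)=\Theta^3\mathcal L_{1/4}\,y
\quad\text{and}\quad
\mathcal L_{1/4}(wy)=w\,\mathcal L_{3/4}\,y.
$$
In the first identity, both sides annihilate $\Theta$ and $\tau\Theta$, and the coefficient of $\vartheta^2y$ on both sides is $M^2/\Theta$. The second identity is Euler's transformation. The $q$-expansions show that $16\,\delta^2G_{-1,r}=\chi(r)G_{3,r}$, while the first part of the proof gives $G_{3,1}=\Psi M$ and $G_{3,3}=-8\Psi^3$. Taking $y=\Theta G_{-1,r}$ in the first identity we find that
$$
16\,\mathcal L_{3/4}(u^{1/4}A_{-1})=u^{1/4}
\quad\text{and}\quad
16\,\mathcal L_{1/4}(u^{3/4}B_{-1})=8u^{3/4}.
$$
Thus the constant terms of $A_{-1}$ and $B_{-1}$ are $1$ and $\frac89$, and the ratio of the coefficients of $u^n$ and $u^{n-1}$ is $-64n^2/(n+r/4)^2$ with $r=1$ and $r=3$, respectively.
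\end{proof}

\begin{proof}[Derivation of Theorem~\textup{\ref{th1}} from Theorem~\textup{\ref{th2}}]
At $\tau=\omega$ we have $q=-e^{-\pi\sqrt7}$, so that $u(\omega)$ is real. Since $j(\omega)=-3375$ and
$$
(1+256u)^3+3375u=(4096u+1)(4096u^2+47u+1),
$$
it follows that $u(\omega)=-2^{-12}$. The $q$-expansions then give $u^{1/4}(\omega)=e^{\pi i/4}/8$ and $w(\omega)=\sqrt{63}/8$. By \eqref{fricke}, at the point $\tau_0=-1/(2\omega)$ we get
\begin{equation}
u^{1/4}=e^{-\pi i/4},\qquad u=-1,\qquad w=-3\sqrt{-7},\qquad\tau_0\Theta=2i\Psi(\omega)=\frac{2i\Omega}\pi.
\label{values}
\end{equation}

The elements of $\Z[\omega]$ coprime to $2$ are $\alpha=m-2n\omega=(m\tau_0+n)/\tau_0$ with $m$ odd. Since $\omega\equiv6\pmod{\fp^3}$ and $\omega\equiv3\pmod{\bar\fp^3}$, inspection of the four residues of $mn$ modulo $4$ shows that
$$
\kappa(\alpha)=\chi_{-8}(m+4n)\chi_8(m+2n)
=\chi(m)\Bigl(\frac{1+i}2\,i^{-mn}+\frac{1-i}2\,i^{-3mn}\Bigr).
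$$
For positive $k\equiv3\pmod4$, formulae \eqref{lattice}--\eqref{values} now yield
\begin{align*}
L(\bar\psi^k,k)&=\tau_0^kC_k\Bigl(\frac{1+i}2\,G_{k,1}(\tau_0)-\frac{1-i}2\,G_{k,3}(\tau_0)\Bigr)\\
&=\frac{4\Omega^k}{(k-1)!}\cdot\frac{B_k(-1)-3\sqrt{-7}\,A_k(-1)}{\sqrt2}.
\end{align*}
In other words, $\Lambda_k=B_k(-1)-3\sqrt{-7}\,A_k(-1)\in\Z[\sqrt{-7}]$. The coefficients of $A_{-1}$ and $B_{-1}$ tend to zero $2$-adically, so we may put $u=-1$ in the congruences of Lemma~\ref{lem-AB}. Hence the limit exists, and
$$
X=\tfrac89\,F(\tfrac34,\tfrac34;64),\qquad Y=-3F(\tfrac14,\tfrac14;64).
$$
Both numbers are irrational by Theorem~\ref{th2}.
\end{proof}

\section{Denominators and supersingular primes}
\label{den}

We treat Theorems~\ref{th2} and~\ref{th3} together. There are three cases:
\begin{itemize}
\item[(I)] $a=b\in\{\frac14,\frac34\}$ and $z=64$, with summation in $\Q_2$;
\item[(II)] $a=b\in\{\frac14,\frac34\}$ and $z=\frac1{64}$, with summation in $\mathbb R$;
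\item[(III)] $a,b$ as in Theorem~\ref{th3} and $z=1$, with summation in $\Q_\ell$.
\end{itemize}
In the first two cases we set $\ell=2$. Put
$$
c_n=\frac{(a)_n(b)_n}{n!^2},\qquad t_k=\frac1{k^2c_k},\qquad
\xi=\sum_{k=1}^\infty t_kz^k=\frac z{ab}\,F(a,b;z).
$$
From here until the end of Section~\ref{det} we \emph{assume that $\xi$ is rational}, and we look for a contradiction. The numbers
\begin{equation}
h_n=z^{-n}c_n\biggl(\xi-\sum_{k=1}^nt_kz^k\biggr)
=\sum_{m=1}^\infty\frac{(n+1)_{m-1}^2}{(a+n)_m(b+n)_m}\,z^m,\qquad n\ge0,
\label{hn}
\end{equation}
are then rational. The second expression shows that $h_n\in\Z_\ell$ in cases (I) and (III), and that the $h_n$ are bounded real numbers in case (II).

Write $d_n$ for the least common multiple of $1,\dots,n$, with $d_0=1$. Let $e_n$ be the least positive integer such that $e_nd_jh_j\in\Z$ for all $j\le n$; clearly, $e_n$ divides $e_{n+1}$. For a prime $p\ne\ell$, put
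$$
T_p=\sum_{j=0}^{p-1}\frac{(1-a)_j(1-b)_j}{j!^2}\,z^{-j}\in\Z_p,
$$
and denote by $\langle x\rangle\in\{0,\dots,p-1\}$ the residue of $x\in\Z_p$ modulo $p$.

\begin{lemma}
\label{lem-den}
We have
$$
\log e_n\le\sum_{\substack{p\le n,\;p\ne\ell\\T_p\not\equiv0\bmod p}}\log p+O(\sqrt n).
$$
\end{lemma}

\begin{proof}
Choose $C\ge1$ such that the numerators of $a+j$ and $b+j$ are at most $Cn$ in absolute value whenever $0\le j<n$. For $p\ne\ell$ and $k\le n$,
\begin{equation}
\ord_p\frac{(a)_k}{k!}=\sum_{s\ge1}\Bigl(\#\{0\le j<k:\ord_p(a+j)\ge s\}-\lfloor k/p^s\rfloor\Bigr),
\label{ord}
\end{equation}
and similarly for $b$. Each summand is $0$ or $1$, and it is $0$ if $p^s>Cn$. Hence $c_k\in\Z_p$, and the power of $p$ in the denominators of $h_0,\dots,h_n$ is $n^{O(1)}$, uniformly in~$p$. The last bound also holds for $p=\ell$. This is clear in cases (I) and (III); in case (II) it follows because $\ord_2(z^{-k}c_k)$ is twice the sum of the binary digits of $k$. Consequently, the primes $p\le\sqrt{Cn}$ contribute $O(\sqrt n)$ to $\log e_n$.

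Now let $p>\sqrt{Cn}$, with $n$ so large that $p\ne\ell$ and $\xi\in\Z_p$. Only $s=1$ contributes to \eqref{ord}, which equals $1$ if $\langle k\rangle>\langle-a\rangle$ and $0$ otherwise. Fix $n'\le n$, and split the sum over $k\le n'$ in the definition of $h_{n'}$ into complete blocks $(m-1)p<k\le mp$ and a last, incomplete one.

For $k$ in the incomplete block we have $0<\langle k\rangle\le\langle n'\rangle$, so that $c_{n'}t_k\in\Z_p$. In particular, $h_{n'}\in\Z_p$ if $p>n'$.

In a complete block we have $\ord_pt_{mp}=-2$ and, for $0\le j<p$,
$$
\frac{t_{mp-j}}{t_{mp}}=\prod_{i=1}^j\frac{(mp+a-i)(mp+b-i)}{(mp-i)^2}
\equiv\frac{(1-a)_j(1-b)_j}{j!^2}\pmod p.
$$
Thus the sum of $t_kz^k$ over the block belongs to $t_{mp}z^{mp}(T_p+p\Z_p)$. For $p\le n'$ it follows that $\ord_p(d_{n'}h_{n'})\ge-1$, and that $\ord_p(d_{n'}h_{n'})\ge0$ if $p$ divides $T_p$. This proves the lemma.
\end{proof}

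\begin{lemma}
\label{lem-ss}
There is a modulus $N$ such that $T_p\equiv0\pmod p$ for all large primes $p$ in half of the reduced residue classes modulo $N$. Consequently,
\begin{equation}
\log e_n\le\tfrac12n+o(n).
\label{en}
\end{equation}
\end{lemma}

\begin{proof}
With $a^*=\langle a-1\rangle$ and $b^*=\langle b-1\rangle$ we have
$$
T_p\equiv\sum_{j\ge0}\binom{a^*}j\binom{b^*}jz^{-j}\pmod p.
$$

In case (III) the sum is $\binom{a^*+b^*}{a^*}$, which is divisible by $p$ when $a^*+b^*\ge p$. Let $N$ be the least common denominator of $a$ and $b$, and let $\bar p$ be an inverse of $p$ modulo~$N$. In terms of fractional parts,
$$
\frac{a^*+b^*}p=\{-a\bar p\}+\{-b\bar p\}+O\Bigl(\frac1p\Bigr).
$$
The main term is different from $1$, because $a+b\notin\Z$. Its values on two opposite residue classes add up to $2$, so it exceeds $1$ on exactly half of the classes.

In cases (I) and (II), let $p>7$ and $y=1/(1-z)$. Pfaff's transformation gives
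$$
T_p\equiv(1-z^{-1})^{a^*}{}_2F_1(-a^*,a^*+1;1;y)
\equiv(1-z^{-1})^{a^*}\sum_{j=0}^{p-1}\frac{(\frac14)_j(\frac34)_j}{j!^2}\,y^j\pmod p.
$$
On the other hand, with $m=(p-1)/2$, the coefficient of $x^{p-1}$ in $(x^3+2x^2+yx)^m$ is
$$
\sum_{j\le m/2}\frac{m!\,2^{m-2j}y^j}{j!^2(m-2j)!}
\equiv2^m\sum_{j=0}^{p-1}\frac{(\frac12)_{2j}}{4^jj!^2}\,y^j
=2^m\sum_{j=0}^{p-1}\frac{(\frac14)_j(\frac34)_j}{j!^2}\,y^j\pmod p.
$$
Up to a unit, therefore, $T_p\bmod p$ is the Hasse invariant of the elliptic curve $v^2=x^3+2x^2+yx$. The $j$-invariant $64(4-3y)^3/(y^2(1-y))$ of this curve equals $255^3$ for $z=64$ and $-15^3$ for $z=\frac1{64}$. In both cases the curve has complex multiplication by an order of $K$ and good reduction at $p$. By Deuring's criterion \cite[Chap.~13, Theorem~12]{La87}, the reduction is supersingular whenever $p$ is inert in~$K$. So we can take $N=7$.

Estimate \eqref{en} follows from Lemma~\ref{lem-den} and the prime number theorem for arithmetic progressions.
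\end{proof}

\section{Six functions on the disc}
\label{six}

The first expression in \eqref{hn} gives the recursion
$$
n^2h_n-z^{-1}(n-1+a)(n-1+b)h_{n-1}=-1\quad\text{for}\;n\ge1.
$$
Hence the series $H(x)=\sum_{n\ge0}h_nx^n$ converges in a complex neighbourhood of the origin and, with $\theta=x\,\d/\d x$, satisfies
\begin{equation}
\mathcal DH=-\frac x{1-x},\quad\text{where}\;\mathcal D=\theta^2-\frac xz(\theta+a)(\theta+b).
\label{ode}
\end{equation}
The hypergeometric operator $\mathcal D$ is singular only at $0,z,\infty$. It is irreducible over $\C(x)$, because $a,b\notin\Z$.

For a power series $f$, write $\tilde f(x)=f(x/(x-1))$, and set
$$
f_1=1,\quad f_2=\log(1-x),\quad f_3=H,\quad f_4=\theta H,\quad f_5=\tilde f_3,\quad f_6=\tilde f_4.
$$
Denote by $[x^j]f$ the coefficient of $x^j$ in $f$. Since $x/(x-1)\in x\Z[[x]]$, for $j\le n$ we have
\begin{equation}
d_n[x^j]f_2\in\Z\qquad\text{and}\qquad d_ne_n[x^j]f_i\in\Z\quad\text{for}\;i=3,\dots,6.
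\label{types}
\end{equation}

\begin{lemma}
\label{lem-ind}
The series $f_1,\dots,f_6$ are linearly independent over $\C(x)$.
\end{lemma}

\begin{proof}
The two-dimensional space $\mathcal R=\C(x)f_1+\C(x)f_2$ is stable under differentiation and under $f\mapsto\tilde f$. Let us check that $H\notin\mathcal R$. If $H=r_1+r_2f_2$ with rational $r_1,r_2$, then \eqref{ode} gives $\mathcal Dr_2=0$. By irreducibility $r_2=0$, so that $H$ is rational. It must have a pole at $x=1$, say of order $m\ge1$. For $z\ne1$, the pole of $\mathcal DH$ at this point has order $m+2$. For $z=1$ it has order $m+1$, since $m(m+1-a-b)\ne0$. Either conclusion contradicts \eqref{ode}.

It follows that the classes of $f_3,f_4$ in $\C((x))/\mathcal R$ span an irreducible differential module of rank $2$, namely the one defined by $\mathcal D$. The classes of $f_5,f_6$ span its pullback under $x\mapsto x/(x-1)$. At $x=1$, the local monodromy of the first module has eigenvalue $1$. That of the second does not, as its exponents are the exponents $a,b$ of $\mathcal D$ at infinity. The two modules are thus not isomorphic, and their sum is direct.
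\end{proof}

We now need a map from the disc which avoids the singularities of these functions. Take
$$
\varphi(\zeta)=\frac{32\zeta(1+\zeta^2)}{(1+\zeta)^2(5+6\zeta+5\zeta^2)}=R\Bigl(\frac{\zeta+\zeta^{-1}}2\Bigr),
\quad\text{where}\;R(s)=\frac{16s}{(s+1)(5s+3)}.
$$
This function is holomorphic for $|\zeta|<1$, and $\varphi'(0)=32/5$.

\begin{lemma}
\label{lem-hol}
The germs $f_i(\varphi(\zeta))$ extend holomorphically to the disc $|\zeta|<1$.
\end{lemma}

\begin{proof}
For $0<|\zeta|<1$, the point $s=(\zeta+\zeta^{-1})/2$ lies outside $[-1,1]$. The formulae
$$
1-R(s)=\frac{(s-1)(5s-3)}{(s+1)(5s+3)}
\quad\text{and}\quad
64-R(s)=\frac{16(4s+3)(5s+4)}{(s+1)(5s+3)}
$$
show that $\varphi$ omits the values $0$, $1$, $64$ and $\infty$ on the punctured disc. This settles the claim for $f_2$. In cases (I) and (III), equation \eqref{ode} continues $H(\varphi(\zeta))$ along every path in the punctured disc. The function is single-valued and holomorphic near the origin, hence it is holomorphic in the whole disc.

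In case (II) we must also consider the value $z=\frac1{64}$. The equation $R(s)=\frac1{64}$ has one root in $(0,1)$ and one in $(1,\infty)$. So $\varphi$ takes the value $\frac1{64}$ at a single point $\zeta_0$ of the disc; we have $0<\zeta_0<1$ and $\varphi([0,\zeta_0])=[0,\frac1{64}]$. In this case the coefficients $h_n$ are bounded, so that $H(\varphi(\zeta))$ is holomorphic in a neighbourhood of the segment $[0,\zeta_0]$. It continues along every path in the rest of the disc, and we conclude as before.

The same reasoning applies to $\theta H$. Finally, the first formula above implies that $\varphi(\zeta)/(\varphi(\zeta)-1)=\varphi(-\zeta)$, which gives the claim for $f_5$ and $f_6$.
\end{proof}

Below, integrals over the unit circle are taken with respect to its Haar probability measure.

\begin{lemma}
\label{lem-J}
For $0<r\le1$,
$$
J(r)=\iint_{|\zeta|=|\zeta'|=1}\log|\varphi(r\zeta)-\varphi(r\zeta')|\le\log\frac{32}5+\frac34.
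$$
\end{lemma}

\begin{proof}
Write $\varphi=P/Q$ with coprime polynomials and $Q(0)=1$. The zeros of $Q$ lie on the unit circle, so that $\int\log|Q(r\zeta)|=0$. Hence $J(r)$ is the mean of $\log|P(r\zeta)Q(r\zeta')-P(r\zeta')Q(r\zeta)|$, and $J(r)\le J(1)$ by subharmonicity.

Put $\gamma=\frac35$. On the unit circle, $s=\Re\zeta$ has distribution $\d\sigma=\d s/(\pi\sqrt{1-s^2})$ on $[-1,1]$, and
$$
R(s)-R(s')=\frac{16}5\cdot\frac{(s-s')(\gamma-ss')}{(s+1)(s+\gamma)(s'+1)(s'+\gamma)}.
$$
For real $y$, the integral $\int\log|s-y|\,\d\sigma(s)$ equals $-\log2$ if $|y|\le1$, and $\arcosh|y|-\log2$ otherwise. Writing $\gamma-ss'=s(\gamma/s-s')$ we get
$$
\iint\log|\gamma-ss'|\,\d\sigma(s)\,\d\sigma(s')=I-2\log2,
\quad\text{where}\;I=\frac2\pi\int_0^\gamma\frac{\arcosh(\gamma/s)}{\sqrt{1-s^2}}\,\d s.
$$
Therefore
$$
J(1)=\log\frac{16}5-\log2+(I-2\log2)+4\log2=\log\frac{32}5+I.
$$
Since $\int_0^1\arcosh(1/t)\,\d t=\pi/2$, we have $I\le\gamma/\sqrt{1-\gamma^2}=\frac34$.
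\end{proof}

\section{The determinant}
\label{det}

The holonomy bound \cite[Theorem~2.5.1]{CDT24} is stated for denominators that are products of least common multiples. Our $e_n$ are not of this shape, so we prove the variant required here in full.

\begin{proof}[Proof of Theorems~\textup{\ref{th2}} and~\textup{\ref{th3}}]
Fix $r<1$ and $\varepsilon>0$ such that $\rho=32r/5$ satisfies $\log\rho>\frac32+2\varepsilon$. Write $\varphi_r(\zeta)=\varphi(r\zeta)$ and $J=J(r)$, and let $n$ be large.

By Lemma~\ref{lem-ind}, the series $x^jf_i$ with $1\le i\le6$ and $0\le j<n$ span a space of dimension $6n$. Its non-zero elements have exactly $6n$ orders of vanishing at the origin, say $\nu_1<\dots<\nu_{6n}$. Consider the determinant
$$
\Delta=\det\bigl([x^{\nu_t}]x^jf_i\bigr),
$$
with rows indexed by $t$ and columns by $(i,j)$. Passing to a basis of the space with orders $\nu_1,\dots,\nu_{6n}$ makes the matrix triangular, so that $\Delta\ne0$.

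We first bound $\Delta$ from below. In each term of its expansion, $n$ factors come from $f_1$, another $n$ from $f_2$, and $4n$ from the remaining functions. Both $d_\nu$ and $e_\nu$ increase with respect to divisibility. Hence \eqref{types} implies that
$$
\Delta\cdot\prod_{t>n}d_{\nu_t}\cdot\prod_{t>2n}e_{\nu_t}\in\Z\setminus\{0\}.
$$
By the prime number theorem and \eqref{en},
\begin{equation}
\log|\Delta|\ge-(1+\varepsilon)\sum_{t>n}\nu_t-\Bigl(\frac12+\varepsilon\Bigr)\sum_{t>2n}\nu_t-O(n).
\label{lower}
\end{equation}

For the upper bound, let $\mu$ be the image under $\varphi_r$ of the Haar measure on the unit circle, and let $U(x)=\int\log|x-y|\,\d\mu(y)$, so that $\int U\,\d\mu=J$. The function $U$ is continuous, being the logarithmic Mahler measure of the non-zero polynomial $xQ(r\zeta)-P(r\zeta)$ in $\zeta$. Uniformly for points $x_1,\dots,x_n$ in the support of $\mu$, we have
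\begin{equation}
\sum_{1\le t<t'\le n}\log|x_t-x_{t'}|-n\sum_{t=1}^nU(x_t)\le\Bigl(-\frac J2+o(1)\Bigr)n^2.
\label{fekete}
\end{equation}
To see this, take any sequence of configurations and pass to a subsequence along which the measures with mass $1/n$ at each $x_t$ converge weakly to some $\mu'$. Truncating the logarithm from below shows that the upper limit of the left-hand side, divided by $n^2$, is at most
$$
\frac12\iint\log|x-y|\,\d\mu'(x)\,\d\mu'(y)-\int U\,\d\mu'.
$$
If this quantity is not $-\infty$, it equals $-\frac12J+\frac12\iint\log|x-y|\,\d(\mu'-\mu)\,\d(\mu'-\mu)$. The last integral is non-positive for any two compactly supported probability measures of finite energy \cite[Lemma~I.1.8]{ST97}, and \eqref{fekete} follows.

The function $J-U\circ\varphi_r$ is continuous on the unit circle and has mean zero. By Fej\'er's theorem there is a polynomial $g$ with $g(0)=0$ such that
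$$
\Re g(\zeta)\le J-U(\varphi_r(\zeta))+\varepsilon\quad\text{for}\;|\zeta|=1.
$$
By Lemma~\ref{lem-hol}, the functions
$$
g_{i,j}(\zeta)=e^{ng(\zeta)}\varphi_r(\zeta)^jf_i(\varphi_r(\zeta))
$$
are holomorphic on the closed unit disc. The operation $f\mapsto e^{ng}\cdot(f\circ\varphi_r)$ takes $x^\nu+\dotsb$ to $\rho^\nu\zeta^\nu+\dotsb$. Using the triangular basis once more, we obtain
$$
\det\bigl([\zeta^{\nu_t}]g_{i,j}\bigr)=\rho^{\nu_1+\dots+\nu_{6n}}\Delta.
$$
By Cauchy's formula, applied in each row, the absolute value of the left-hand side is at most the maximum of $|\det(g_{i,j}(\zeta_t))|$ over $|\zeta_1|=\dots=|\zeta_{6n}|=1$.

Expand the latter determinant by Laplace's rule along its six blocks of columns. There are at most $6^{6n}$ terms, each a product of six minors of size $n$. Every minor is a Vandermonde determinant in $n$ of the points $\varphi_r(\zeta_t)$, multiplied by the corresponding $n$ values of $e^{ng}\cdot(f_i\circ\varphi_r)$. By \eqref{fekete} and the choice of $g$, its absolute value is at most $\exp\bigl((\frac12J+\varepsilon+o(1))n^2\bigr)$. Thus
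\begin{equation}
\log|\Delta|+\log\rho\cdot\sum_{t=1}^{6n}\nu_t\le(3J+6\varepsilon+o(1))n^2.
\label{upper}
\end{equation}

Substitute \eqref{lower} into \eqref{upper}. Every $\nu_t$ then has a positive coefficient on the left, so we may replace $\nu_t$ by its lower bound $t-1$. Dividing by $n^2$ and letting $n\to\infty$, and then $\varepsilon\to0$, we arrive at
$$
18\log\rho-\frac{35}2-8\le3J.
$$
Now apply Lemma~\ref{lem-J} and let $r\to1$. The result is
$$
15\log\frac{32}5\le\frac{111}4,\qquad\text{that is,}\qquad\log\frac{32}5\le1.85.
$$
But $\log\frac{32}5=1.8562\dotsc$. This contradiction shows that $\xi$ is irrational in each of the cases (I)--(III).
\end{proof}

\section{Concluding remarks}

The supersingular primes are essential to the argument. Without Lemma~\ref{lem-ss} we would only have $\log(d_ne_n)\le2n+o(n)$, and $2$ already exceeds $\log\varphi'(0)$.

We should also state what Theorem~\ref{th1} does not give. The algebra $K\otimes\Q_2$ is the product of the completions of $K$ at $\fp$ and $\bar\fp$, so the limit is a pair formed by a $\fp$-adic and a $\bar\fp$-adic $L$-value. We have shown that their sum, and their difference divided by $\sqrt{-7}$, are irrational. We have not shown that either member of the pair on its own lies outside $K$. That would require excluding a relation over $K$ between $1$, $X$ and $Y$ which holds at only one of the two places, and our series would then be integral at that place only. Nor do we claim anything about the complex value $L(\psi,2)$.

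\end{document}
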